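\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\meas}{meas}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

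\title[Reducibility on arbitrary surfaces]{Reducibility of time periodic relativistic Schr\"odinger and Klein--Gordon equations on arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Klein--Gordon equation with positive energy and a time periodic potential of any size is reducible for almost every frequency, on every closed surface and every bounded planar domain. The same holds for the relativistic Schr\"odinger equation with perturbations of order less than $-1/2$. The only information used about the surface is the growth rate of its eigenvalues. The order $-1/2$ is sharp: for every larger order there is a perturbation on a spherical lune which produces unbounded solutions for all frequencies in an interval.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the relativistic Schr\"odinger equation
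\begin{equation}\label{RS}
\ii\partial_t u=(-\Delta+\fm^2)^{\frac12}u+\mathcal W(\omega t)u,\qquad x\in M,\quad t\in\R,
\end{equation}
and the Klein--Gordon equation
\begin{equation}\label{KG}
\partial_{tt}u-\Delta u+\fm^2u+V(\omega t,x)u=0,\qquad x\in M,\quad t\in\R .
\end{equation}
Here $M$ is any non-empty open subset of a closed Riemannian surface, and $\Delta$ is the Laplacian with Dirichlet conditions. In particular, $M$ can be any closed surface or any bounded domain of $\R^2$. The mass $\fm\ge0$ is fixed. The perturbations are $2\pi$-periodic in $\theta=\omega t$ and need not be small. We look for a time periodic change of variables, bounded on Sobolev spaces, which makes the equation autonomous and diagonal, up to one finite block.

Reducibility is well understood in one space dimension, even for unbounded quasi-periodic perturbations, see \cite{BG,LY,BBM}. Sun--Li \cite{SL} treated \eqref{RS} on the circle with small perturbations of order $1/2$. Berti--Feola--Procesi--Terracina \cite{BFPT} treated the Klein--Gordon equation on the circle with small perturbations of maximal order. In higher dimension there are results for the Schr\"odinger equation on tori \cite{EK} and on Zoll manifolds \cite{FGN}, for the Klein--Gordon equation on spheres \cite{GP}, and for a special class of wave equations on tori \cite{Mo}. All of them rely on a precise description of the spectrum, which comes from the integrability or the periodicity of the geodesic flow. Equations with linear dispersion are especially delicate, because the differences of their eigenvalues can be dense in $\R$. We refer to the discussion in \cite{BB}.

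For a general surface no such description exists. The eigenvalues of $(-\Delta+\fm^2)^{1/2}$ grow like $a^{1/2}$, $a\to\infty$, so their mean spacing tends to zero, and almost nothing is known about individual gaps. Periodically driven systems with shrinking gaps were studied by Howland \cite{How}, Barbaroux--Joye \cite{BJ} and Duclos--Lev--\v S\v tov\'\i\v cek \cite{DLS}. They exclude absolutely continuous spectrum, or bound the energy by a power of $t$. They assume that the matrix of the perturbation decays in the difference of the \emph{indices} of the eigenvalues, which is not to be expected for a potential on a general surface. The $t^\epsilon$ bounds of \cite{BGMR} also need a structured spectrum. For the Floquet theory of evolution equations in general, see \cite{Ku}.

We show that in dimension two, and for periodic forcing, neither spectral structure nor smallness is needed. For almost every $\omega$, equation \eqref{KG} is reducible, and so is \eqref{RS} when $\mathcal W$ has order less than $-1/2$. We know of no earlier result of this kind for \eqref{KG} on a general surface or domain, even for small $V$. A theme of \cite{SL} is how the admissible order of the perturbation depends on the unperturbed spectrum. For arbitrary surfaces we answer this question, apart from the endpoint: the threshold is $-1/2$.

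The proof uses no KAM iteration. It has two main steps. In the first step we show that energy cannot cross a dyadic shell $[N,2N]$. A crossing would force the arithmetic progression $z+\omega\ell$, $N\le\ell\le2N$, to meet a thin resonant set very often. This has to be excluded for \emph{every} Floquet exponent $z$, while only $\omega$ can be chosen. It is therefore a problem of Kakeya type. We solve it by C\'ordoba's $L^2$ argument \cite{Co}, applied to pairs of resonant eigenvalues and combined with a Hilbert--Schmidt bound for the coupling. The link between progressions and Kakeya sets goes back to Bourgain \cite{Bo}.

In the second step we show that a Floquet solution cannot live in two distant shells. The exclusion of double resonances is a standard idea in Anderson localization \cite{FMSS}. Here we regard $1/\omega$ as an eigenvalue of a self-adjoint pencil, as in Krein's theory of periodic Hamiltonian systems \cite{YS}, and use the convexity of sums of eigenvalues. The same argument controls collisions of Floquet multipliers of opposite signature. This is what allows large potentials in \eqref{KG}.

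\begin{rem}
Some frequencies have to be excluded, since resonant forcing can produce growth of Sobolev norms, see \cite{Ma}. For \eqref{KG}, parametric resonance occurs on open sets of frequencies, already for $V=\varepsilon\cos\theta$. Our result says that for almost every $\omega$ it involves finitely many modes and is the only instability.
\end{rem}

\begin{rem}
We treat one forcing frequency. The quasi-periodic problem on a general surface remains open. As the perturbation is large, our transformation is not close to the identity, and we prove its continuity in $\theta$ in the strong topology only.
\end{rem}

Section 2 contains the statements. In Section 3 we put both equations in a common form and introduce the Floquet operator. Section 4 carries out the first step. Section 5 carries out the second step and proves an abstract reducibility theorem, which is applied in Section 6. The counterexample is constructed in Appendix A.

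Notations: We write $\T=\R/2\pi\Z$ and $\langle\ell\rangle=\max\{1,|\ell|\}$. The relation $X\lesssim Y$ means $X\le CY$, and $X\asymp Y$ means $X\lesssim Y\lesssim X$. A quantity is $O(N^{-\infty})$ if it is bounded by $C_AN^{-A}$ for every $A$. The dependence of the constants is specified in Section 3.

\section{Main results}

\subsection{Function spaces and reducibility}

For $s\in\R$, let $\mathrm H^s$ be the complex Hilbert space with norm $\|(1-\Delta)^{s/2}u\|_{L^2(M)}$. Set
\[
\mathrm E^s=\mathrm H^{s+\frac12}\times \mathrm H^{s-\frac12},\qquad
\mathrm h^s=\Big\{(c_j)_{j\ge1}:\ \sum_j j^{s}|c_j|^2<\infty\Big\}.
\]
We regard \eqref{KG} as an equation for $(u,\partial_tu)\in\mathrm E^s$. The energy space is $\mathrm E^{1/2}=H^1_0\times L^2$. By the min-max principle, comparing $M$ with the ambient surface and with a small disc, the $a$-th eigenvalue of $1-\Delta$ is $\asymp a$. Thus $\mathrm h^s$ is the space $\mathrm H^s$ written in an eigenbasis.

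\begin{defn}\label{def:red}
Let $U(t)$ be the propagator, from time $0$ to time $t$, of a linear equation of period $2\pi/\omega$ on a space $X^s$. The equation is \emph{reducible on $X^s$, with $d$ hyperbolic modes}, if
\[
U(t)=\mathcal U(\omega t)\,e^{-\ii t\mathbf H^\infty}\,\mathcal U(0)^{-1},\qquad
\mathbf H^\infty=\mathbf B\oplus\diag\{z_j\mid j\ge1\},
\]
where the $z_j$ are real, $\mathbf B$ is a $d\times d$ matrix without real eigenvalues, $d<\infty$, and $\mathcal U(\theta):\C^d\oplus\mathrm h^s\to X^s$, $\theta\in\T$, is a strongly continuous family of isomorphisms with $\sup_\theta\|\mathcal U(\theta)^{\pm1}\|<\infty$.
\end{defn}

In other words, $u=\mathcal U(\omega t)v$ transforms the equation into $\ii\partial_tv=\mathbf H^\infty v$.

\subsection{Main results}

We use the following conditions on the perturbations.

\textbf{(C1)}: $\mathcal W(\theta)$ is Hermitian and has order $-\mu$, in the sense that $\mathcal W\in C^\infty(\T,\cL(\mathrm H^s,\mathrm H^{s+\mu}))$ for all $s\in\R$.

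\textbf{(C2)}: $V\in C^\infty(\T,L^\infty(M,\R))$, and there is $c>0$ such that $-\Delta+\fm^2+V(\theta,\cdot)\ge c$ for all $\theta$.

On a closed surface, (C1) holds for every smooth family of symmetric pseudo-differential operators of order $-\mu$.

\begin{thm}\label{THM1}
Assume \textbf{(C1)} with $\mu>\frac12$. For almost every $\omega>0$, equation \eqref{RS} is reducible on $\mathrm H^s$ for all $s\in\R$, with no hyperbolic modes. The transformation does not depend on $s$ and is unitary for $s=0$.
\end{thm}

\begin{thm}\label{THM2}
Assume \textbf{(C2)}. For almost every $\omega>0$, equation \eqref{KG} is reducible on $\mathrm E^s$ for $|s|<1$, and in particular on the energy space. If $M$ is a closed surface and $V\in C^\infty(\T\times M)$, this holds for all $s\in\R$.

If $-\Delta+\fm^2>0$ and $V$ is replaced by $\varepsilon V$, there are no hyperbolic modes for all $\omega\in[1,2]$ outside a set whose measure tends to $0$ as $\varepsilon\to0$.
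\end{thm}

These theorems describe the long time behavior of all solutions.

\begin{cor}\label{cor}
For almost every $\omega>0$ the following hold.
\begin{enumerate}
\item Under the assumptions of Theorem \ref{THM1}, every solution of \eqref{RS} with $u(0)\in\mathrm H^s$ is almost periodic in $\mathrm H^s$, and
\[
C_{s,\omega}^{-1}\|u(0)\|_{\mathrm H^s}\le\|u(t)\|_{\mathrm H^s}\le C_{s,\omega}\|u(0)\|_{\mathrm H^s},\qquad t\in\R .
\]
\item Under \textbf{(C2)}, the same holds for \eqref{KG} in the energy space, for all initial data in a closed subspace of finite codimension. Every other solution grows exponentially as $t\to+\infty$ or as $t\to-\infty$.
\end{enumerate}
\end{cor}

The condition $\mu>\frac12$ in Theorem \ref{THM1} cannot be relaxed, except possibly to $\mu=\frac12$.

\begin{thm}\label{THM3}
Let $M\subset\mathbb S^2$ be a lune of opening angle $\pi/\sqrt2$ and $0<\mu<\frac12$, or let $M=\T^2$ and $0<\mu<\frac13$. There is a perturbation satisfying \textbf{(C1)} such that, for every $\omega\in[1,2]$ and every $s>0$, equation \eqref{RS} has a solution with $u(0)\in\mathrm H^s$ and $\sup_t\|u(t)\|_{\mathrm H^s}=\infty$. Any finite number of the seminorms of $\mathcal W$ can be made arbitrarily small.
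\end{thm}

We do not claim that this perturbation is pseudo-differential.

\section{Matrix representation of the Floquet operator}

Let $\cH$ be a Hilbert space with a finite or countable orthonormal basis $(e_a)_{a\ge1}$. Let $\Lambda e_a=\lambda_ae_a$, with $\lambda_a$ non-decreasing, and let $Je_a=\pm e_a$, the sign depending on $a$. Denote by $\cH^s$ the space with norm $\|\Lambda^su\|$. We study
\begin{equation}\label{abs}
\ii\partial_tu=J\big(\Lambda+W(\omega t)\big)u,\qquad W(\theta)=\sum_{k\in\Z}\hat W(k)e^{-\ii k\theta},\qquad\omega\in[1,2],
\end{equation}
under the following assumptions, where $c_0>0$, $\frac12<\mu\le1$, and $\rho\ge0$ is an integer.

\textbf{(A1)} $c_0a^{1/2}\le\lambda_a\le c_0^{-1}a^{1/2}$.

\textbf{(A2)} $\Lambda^{\mu/2}W\Lambda^{\mu/2}\in C^\infty(\T,\cL(\cH))$ and $W\in C^\infty(\T,\cL(\cH^\rho))$.

\textbf{(A3)} $W(\theta)$ is Hermitian, $\hat W(0)=0$, and $\Lambda+W(\theta)\ge c_0$.

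By the \emph{data} we mean $c_0,\mu,\rho$ and upper bounds for the seminorms in (A2). Implicit constants depend only on the data and, from Section \ref{sec:loc} on, on one further number $N_0$. They never depend on $\dim\cH$. \emph{Until Section \ref{sec:limit}, except in the statement of Theorem \ref{thm:red}, we assume that $\dim\cH<\infty$.}

Write $[u,v]=\langle Ju,v\rangle$ and $u^\pm=\frac12(1\pm J)u$. The propagator $U(t)$ of \eqref{abs} preserves $[\cdot,\cdot]$. Moreover,
\begin{equation}\label{prop}
\|U(t)^{\pm1}\|_{\cL(\cH^s)}\lesssim1\qquad\text{for }|t|\le2\pi,\quad|s|\le\rho+1 .
\end{equation}
For $s=\rho$ this follows from the Duhamel formula and the Gronwall inequality. For $s=\rho+1$, differentiate \eqref{abs} in $t$ and use $\|u\|_{\cH^{\rho+1}}\asymp\|\partial_tu\|_{\cH^\rho}+\|u\|_{\cH^\rho}$. The other cases follow from $U^{-1}=JU^*J$ and interpolation.

We identify $\psi(\theta)=\sum_\ell\psi_\ell e^{-\ii\ell\theta}\in L^2(\T,\cH)$ with $(\psi_\ell)\in\ell^2(\Z,\cH)$, and call $\ell$ a \emph{site}. Put $(\cN\psi)_\ell=\ell\psi_\ell$. The function $e^{-\ii zt}\psi(\omega t)$ solves \eqref{abs} if and only if $\bK\psi=z\psi$, where
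\[
\bK=J(\Lambda+W)-\omega\cN,\qquad
(\bK\psi)_\ell=(J\Lambda-\omega\ell)\psi_\ell+J\sum_{k\ne0}\hat W(k)\psi_{\ell-k}.
\]
The Floquet operator $\bK$ is symmetric for $[\cdot,\cdot]$. The exponent $z$ is defined modulo $\omega$, and $\bK-JW$ is self-adjoint. Hence it suffices to consider
\[
z\in\mathcal Z:=\big\{|\operatorname{Re}z|\le1,\ |\operatorname{Im}z|\le\sup\nolimits_\theta\|W(\theta)\|\big\}.
\]

\begin{defn}
The \emph{slope} of a vector $\psi\neq0$ is
\[
\fs(\psi)=\frac{[\psi,\psi]}{\langle(\Lambda+W)\psi,\psi\rangle}.
\]
For $z\in[-1,1]$, an \emph{$N$-quasimode} at $(\omega,z)$ is a unit vector $\psi$ supported in $|\ell|\le N$ with $\|(\bK-z)\psi\|\le N^{-30}$.
\end{defn}

The slope of an approximate eigenvector detects its position.

\begin{lem}\label{lem:outer}
Let $z\in\mathcal Z$, $\|\psi\|=1$ and $\|(\bK-z)\psi\|\le1$. Then
\begin{equation}\label{wrong}
\sum_{\ell>0}\ell^2\|\psi_\ell^-\|^2+\sum_{\ell<0}\ell^2\|\psi^+_\ell\|^2\lesssim1 .
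\end{equation}
If moreover $\psi$ is supported in $L\le\sigma\ell\le4L$, with $\sigma=\pm1$ and $L$ large, then
\begin{equation}\label{slope}
\sigma[\psi,\psi]\ge\frac12,\qquad\frac1{24L}\le\sigma\fs(\psi)\le\frac2L .
\end{equation}
\end{lem}

\begin{proof}
We have $\|(J\Lambda-\omega\cN)\psi\|\lesssim1$. On the components appearing in \eqref{wrong}, this diagonal operator has absolute value $\Lambda+\omega|\cN|$. This proves \eqref{wrong}, and the first bound of \eqref{slope} follows. By \eqref{wrong} again,
\[
\langle(\Lambda+W)\psi,\psi\rangle=\omega[\cN\psi,\psi]+O(1)=\omega\langle|\cN|\psi,\psi\rangle+O(1)\in[L/2,12L].
\]
This gives the second bound.
\end{proof}

\section{Barriers to the transfer of energy}

In this section $N$ is a large integer, and
\begin{equation}\label{param}
\delta=\frac{2\mu-1}{40},\qquad r=\lceil N^\delta\rceil,\qquad\eta=N^{-1}r^{-24}.
\end{equation}
For $x\ge0$ let $D_x=|\Lambda-x|+\eta$. For $z\in[-1,1]$ let $x_\ell=|z+\omega\ell|$.

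\begin{defn}
A site $\ell$ is \emph{good} for $(\omega,z)$ at scale $N$ if
\[
\dist(x_\ell,\operatorname{spec}\Lambda)\ge\eta\qquad\text{and}\qquad
\big\|D_{x_\ell}^{-1/2}\hat W(k)D_{x_{\ell-k}}^{-1/2}\big\|\le\frac1{16r}\quad\text{for }0<|k|\le r.
\]
A site $p$ is a \emph{barrier} if all sites $\ell$ with $|\ell-p|\le2r^2$ are good.
\end{defn}

An eigenvector can be cut at a barrier with a negligible error.

\begin{lem}\label{lem:cut}
Let $\bK\psi=z\psi$, $\|\psi\|=1$, $z\in\mathcal Z$, and let $p$ be a barrier for $(\omega,\operatorname{Re}z)$ at scale $N$. Then $\|(\bK-z)\mathbf 1_{\{\ell>p\}}\psi\|=O(N^{-\infty})$.
\end{lem}

\begin{proof}
Put $y_\ell=\|D_{x_\ell}^{1/2}\psi_\ell\|$. At a good site,
$|J\Lambda-\omega\ell-z|\ge|\Lambda-x_\ell|\ge\frac12D_{x_\ell}$.
Multiply the $\ell$-th component of the eigenvalue equation by $D_{x_\ell}^{-1/2}$. Since $\sum_{|k|>r}\|\hat W(k)\|=O(N^{-\infty})$, we obtain at every good site
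\[
y_\ell\lesssim\eta^{-1/2}\qquad\text{and}\qquad y_\ell\le\frac14\max_{|k|\le r}y_{\ell-k}+O(N^{-\infty}).
\]
Apply the second inequality $r$ times and then the first one. This gives $y_\ell=O(N^{-\infty})$, and hence $\|\psi_\ell\|=O(N^{-\infty})$, for $|\ell-p|\le r$.

The vector to be estimated is the commutator of $JW$ and $\mathbf 1_{\{\ell>p\}}$, applied to $\psi$. The harmonics $|k|\le r$ contribute only through the $\psi_\ell$ with $|\ell-p|\le r$. The other harmonics contribute $O(N^{-\infty})$.
\end{proof}

Barriers will be found by means of the following Kakeya estimate for progressions.

\begin{lem}\label{lem:kak}
Let $0<h\le1/N$, $\vartheta>0$ and $\cT\subset\R\times[1,2]$. Put $\cT^h=\cT+(-h,h)^2$. Let $\mathcal B$ be the set of $\omega\in[1,2]$ for which there exists $z\in[-1,1]$ with
\[
\#\{\ell\in\Z\cap[N,2N]:\ (z+\omega\ell,\omega)\in\cT\}\ge\vartheta N.
\]
Then $\mathcal B$ is covered by finitely many intervals of total length
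\[
\lesssim\frac{\log N}{\vartheta^2}\cdot\frac{\meas\cT^h}{N^2h}.
\]
\end{lem}

\begin{proof}
Tile the plane by half-open squares of side $h$. Let $n_I$ be the number of squares in the row $\R\times I$ which meet $\cT$. Then $\sum_In_I\le h^{-2}\meas\cT^h$.

Fix a row. Choose a maximal $h/N$-separated set $\omega_1<\dots<\omega_Q$ in $\mathcal B\cap I$, and corresponding numbers $z_1,\dots,z_Q$. Note that $Q\le N$. Let $A_j$ be the set of pairs $(\ell,S)$ such that $\ell\in[N,2N]$, the point $(z_j+\omega_j\ell,\omega_j)$ belongs to $\cT$, and $S$ is the square containing it. Then $\vartheta N\le\#A_j\le N+1$.

If $(\ell,S)\in A_i\cap A_j$, then $|z_i-z_j+(\omega_i-\omega_j)\ell|\le h$. Hence $\#(A_i\cap A_j)\le3N/|i-j|$ for $i\neq j$. Since $|z_j|\le1$ and $Nh\le1$, each square is paired with $O(1)$ values of $\ell$. Hence $\#\bigcup_jA_j\lesssim n_I$. The Cauchy--Schwarz inequality gives
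\[
(Q\vartheta N)^2\le\#\Big(\bigcup_jA_j\Big)\sum_{i,j}\#(A_i\cap A_j)\lesssim n_I\,QN\log N .
\]
So $Q\lesssim n_I\log N/(\vartheta^2N)$. The set $\mathcal B\cap I$ is covered by $Q$ intervals of length $2h/N$. Summing over the rows finishes the proof.
\end{proof}

The lemma is useful when a row contains fewer than $N^2$ squares, by a power of $N$. There are about $N^2$ eigenvalues of size $N$, so it just fails for the set of resonances with a single eigenvalue. We apply it to pairs of resonances instead.

\begin{prop}\label{prop:bar}
There is a finite union of intervals $\mathcal B_N$, with $\meas\mathcal B_N\lesssim N^{-\delta}$, with the following property. For $\omega\in[1,2]\setminus\mathcal B_N$ and every $z\in[-1,1]$, each of $[N,2N)$ and $(-2N,-N]$ contains a barrier at scale $N$.
\end{prop}

\begin{proof}
We consider $[N,2N)$. The other interval is treated in the same way, after replacing $\ell$, $z$, $\hat W(k)$ by $-\ell$, $-z$, $\hat W(-k)$.

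\emph{Step 1: the coupling.} Let $\Pi$ be the spectral projection of $\Lambda$ on $[N/4,6N]$. For $0<|k|\le r$ define
\[
G_k(x,y)=\big\|D_x^{-1/2}\Pi\hat W(k)\Pi D_y^{-1/2}\big\|_{HS}^2
=\sum_{a,b}\frac{|\langle\Pi\hat W(k)\Pi e_b,e_a\rangle|^2}{(|\lambda_a-x|+\eta)(|\lambda_b-y|+\eta)} .
\]
Since $\rank\Pi\lesssim N^2$ and $\|\Pi\hat W(k)\Pi\|\lesssim N^{-\mu}$,
\begin{equation}\label{HS}
\int_0^{6N}\!\!\int_0^{6N}G_k(x,y)\,dx\,dy\lesssim N^{2-2\mu}\log^2N .
\end{equation}
For $x\in[N/2,5N]$ we have $\|D_x^{-1/2}(1-\Pi)\|\lesssim N^{-1/2}$ and $\|D_x^{-1/2}\Pi\Lambda^{-\mu/2}\|\lesssim\eta^{-1/2}N^{-\mu/2}$. Hence, for $x,y\in[N/2,5N]$,
\begin{equation}\label{far}
\big\|D_x^{-1/2}\hat W(k)D_y^{-1/2}\big\|\le G_k(x,y)^{1/2}+Cr^{12}N^{-\mu/2}\le G_k(x,y)^{1/2}+\frac1{32r}.
\end{equation}
The last step uses $13\delta<\mu/2$.

\emph{Step 2: the resonant sets.} Call an interval $[j,j+1)\subset[0,6N)$, $j\in\Z$, \emph{crowded} if it contains more than $Nr^{10}$ eigenvalues. Let $\mathcal C$ be the union of the crowded intervals, so that $\meas\mathcal C\lesssim Nr^{-10}$. Let $\Sigma$ be the set of eigenvalues in $[0,6N)\setminus\mathcal C$. Define the following subsets of $[N-1,4N+1]\times[1,2]$:
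\begin{align*}
\cT_0&=\{(x,\omega):\dist(x,\mathcal C)\le1\},\\
\cT_k&=\{(x,\omega):\dist(x,\Sigma)<\eta,\ \dist(x+k\omega,\Sigma)<\eta\},&&1\le k\le C_1r^2,\\
\mathcal S_k&=\{(x,\omega):G_k(x,x-k\omega)>(32r)^{-2}\},&&0<|k|\le r .
\end{align*}
Here $C_1$ is a large absolute constant.

Suppose that $[N,2N)$ contains no barrier for $(\omega,z)$. Then $\gtrsim N/r^2$ of its sites are not good. By \eqref{far}, for each such site $\ell$ either $(x_\ell,\omega)\in\cT_0$, or $(x_\ell,\omega)\in\mathcal S_k$ for some $k$, or $\dist(x_\ell,\Sigma)<\eta$. If the last case occurs for $\gtrsim N/r^2$ sites, then at least half of the gaps between consecutive such sites are at most $C_1r^2$. Some gap $k$ then occurs $\gtrsim N/r^4$ times. In all cases, one of the sets $\cT_0,\cT_k,\mathcal S_k$ contains $(z+\omega\ell,\omega)$ for $\gtrsim N/r^4$ sites $\ell\in[N,2N]$.

\emph{Step 3: measure estimates.} We apply Lemma \ref{lem:kak} with $\vartheta\asymp r^{-4}$. For $\cT_0$ we take $h=1/N$, and find
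\[
\frac{\meas\cT_0^h}{N^2h}\lesssim r^{-10}.
\]
For the other sets we take $h=\eta$. On $\cT_k^\eta$ we have $\dist(x,\Sigma)\le2\eta$ and $\dist(x+k\omega,\Sigma)\le3k\eta$. The first condition confines $x$ to a set of measure $\lesssim N^2\eta$. For fixed $x$, the second one involves $\lesssim kNr^{10}$ points of $\Sigma$, and each of them allows an interval of $\omega$ of length $6\eta$. Therefore
\[
\sum_{1\le k\le C_1r^2}\frac{\meas\cT_k^\eta}{N^2\eta}\lesssim r^{14}N\eta=r^{-10}.
\]
When $x$ and $\omega$ move by at most $\eta$, the quantity $G_k(x,x-k\omega)$ changes by a factor at most $2(r+2)$. So it is $\gtrsim r^{-3}$ on $\mathcal S_k^\eta$. By \eqref{HS}, the Chebyshev inequality and \eqref{param},
\[
\sum_{0<|k|\le r}\frac{\meas\mathcal S_k^\eta}{N^2\eta}\lesssim r^{28}N^{1-2\mu}\log^2N\lesssim r^{-10}.
\]
This is the place where $\mu>\frac12$ is needed. The total length of the excluded intervals is $\lesssim r^{-2}\log N\lesssim N^{-\delta}$.
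\end{proof}

\section{Reducibility}

\subsection{The reducibility theorem}

\begin{thm}\label{thm:red}\textbf{(The Reducibility Theorem)}
Assume \textbf{(A1)}--\textbf{(A3)} with $\dim\cH=\infty$, and let $\alpha\in(0,1)$. There is a Borel set $\Omega_\alpha\subset[1,2]$ of measure at least $1-\alpha$ such that, for $\omega\in\Omega_\alpha$, equation \eqref{abs} is reducible on $\cH^s$ for all $|s|<\rho+1$. The set $\Omega_\alpha$ and the transformation do not depend on $s$ or $\rho$.

There is $\kappa>0$, depending only on $\alpha$ and the data, such that there are no hyperbolic modes if $\sup_\theta\|W(\theta)\|<\kappa$. If $J=\mathrm{Id}$, there are no hyperbolic modes and the transformation is unitary for $s=0$.
\end{thm}

We first prove uniform estimates in finite dimension, and then pass to the limit.

\subsection{The non-resonance condition}

The next lemma takes the place of the second Melnikov conditions. It allows resonances, but only between states of nearly the same slope.

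\begin{lem}\label{lem:nonres}
For large $N$ there is a finite union of intervals $\mathcal R_N$, with $\meas\mathcal R_N\lesssim N^{-2}$, with the following property. If $\omega\in[1,2]\setminus\mathcal R_N$, $z\in[-1,1]$, and $\psi,\psi'$ are $N$-quasimodes at $(\omega,z)$, then
\[
|\fs(\psi)|\ge N^{-5},\qquad\frac12\le\frac{\fs(\psi')}{\fs(\psi)}\le2 .
\]
\end{lem}

\begin{proof}
We work in the space of vectors supported in $|\ell|\le N$. Let $B$ be the compression of $\Lambda+W$ to this space. By (A3) and the boundedness of $W$, we have $B\gtrsim\Lambda$. Consider the Hermitian pencil
\[
F(\zeta)=B^{-1/2}J(\cN+\zeta)B^{-1/2}=F_0+\zeta F_1,\qquad\|F_1\|\lesssim1,\qquad|\zeta|\le2,
\]
with eigenvalues $t_1(\zeta)\ge t_2(\zeta)\ge\cdots$. Let $D$ be the number of eigenvalues of $B$ below $4(N+2)$. Then $D\lesssim N^3$. Since $F(\zeta)\le(N+2)B^{-1}$, the inequality $t_k(\zeta)>\frac14$ implies $k\le D$. By the Ky Fan principle \cite{Bh},
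\[
f_k(\zeta):=t_1(\zeta)+\dots+t_k(\zeta)=\max_P\tr\big(PF(\zeta)\big),
\]
where $P$ runs over the orthogonal projections of rank $k$. So $f_k$ is convex and $|f_k'|\lesssim k$. We put $f_0=0$.

Let $\gamma=N^{-6}$ and $h=N^{-17}$. Divide $[-1,1]$ into intervals $I$ of length $h$, and let $3I$ be the concentric interval of length $3h$. Call $I$ \emph{bent} if some $f'_k$, $k\le D$, increases by more than $\gamma$ on $3I$. There are $\lesssim D^2/\gamma$ bent intervals. If $I$ is not bent, choose numbers $m_k=m_k(I)$, with $m_0=0$, such that $|f_k'-m_k|\le\gamma$ almost everywhere on $3I$.

Let $I$ be not bent, let $\zeta\in I$, and let $P$ be an orthogonal projection of rank $k\le D$. Then
\begin{equation}\label{fan}
\tr\big(PF(\zeta)\big)\ge f_k(\zeta)-2\gamma h\quad\Longrightarrow\quad|\tr(PF_1)-m_k|\le3\gamma .
\end{equation}
Indeed, $\pm h\tr(PF_1)\le f_k(\zeta\pm h)-f_k(\zeta)+2\gamma h\le\pm hm_k+3\gamma h$.

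Define $\mathcal R_N$ as the set of $\omega\in[1,2]$ such that $\dist(\omega^{-1},t_k(I))\le\gamma h$ for some $1\le k\le D$ and some $I$ which is either bent or satisfies $|m_k-m_{k-1}|\le2N^{-5}$. The interval $t_k(I)$ has length $\lesssim h$ in the first case and $\lesssim N^{-5}h$ in the second. Hence
\[
\meas\mathcal R_N\lesssim D^3h/\gamma+DN^{-5}\lesssim N^{-2}.
\]

Now let $\omega\notin\mathcal R_N$ and let $\psi$ be an $N$-quasimode at $(\omega,z)$. Put $\zeta=z/\omega$ and $\varphi=B^{1/2}\psi/\|B^{1/2}\psi\|$, and fix an interval $I$ containing $\zeta$. Since $J(\bK-z)=\Lambda+W-\omega J(\cN+\zeta)$, we have
\[
\|(F(\zeta)-\omega^{-1})\varphi\|\lesssim N^{-30},\qquad\langle F_1\varphi,\varphi\rangle=\fs(\psi).
\]
As $\gamma h=N^{-23}$, there is a unit vector $\tilde\varphi$ in the spectral subspace of $F(\zeta)$ for $[\omega^{-1}-\gamma h,\omega^{-1}+\gamma h]$ with $\|\varphi-\tilde\varphi\|\lesssim N^{-7}$. Let $k$ be the least index such that $t_k(\zeta)$ lies in this interval. Then $k\le D$. By the definition of $\mathcal R_N$, the interval $I$ is not bent and $|m_k-m_{k-1}|>2N^{-5}$.

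Let $P$ be the spectral projection for $t_1(\zeta),\dots,t_{k-1}(\zeta)$. Apply \eqref{fan} to $P$ and to $P+\langle\cdot,\tilde\varphi\rangle\tilde\varphi$, and subtract. We get
\[
\fs(\psi)=m_k-m_{k-1}+O(N^{-6}).
\]
The number $m_k-m_{k-1}$ depends only on $(\omega,z)$, so both assertions follow.
\end{proof}

\subsection{Localization of the Floquet solutions}\label{sec:loc}

For a large power of two $N_0$, set
\[
\Omega=[1,2]\setminus\bigcup_{N\ge N_0,\ N\text{ dyadic}}(\mathcal B_N\cup\mathcal R_N).
\]
Then $\meas([1,2]\setminus\Omega)\lesssim N_0^{-\delta}$. We fix $N_0$, depending only on $\alpha$ and the data, so that this measure is at most $\alpha$.

\begin{prop}\label{prop:loc}
There is $\kappa>0$, depending only on $N_0$ and the data, with the following property. Let $\omega\in\Omega$, $z\in\mathcal Z$, $\bK\psi=z\psi$ and $\|\psi\|=1$. Then there is a site $\ell_*$ such that, with $E=\langle\ell_*\rangle$:

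\textbf{(A)}: $\|\psi_\ell\|=O\big((E+|\ell|)^{-\infty}\big)$, unless $\ell_*\neq0$ and $\frac1{400}\le\ell/\ell_*\le400$.

\textbf{(B)}: Either $|\operatorname{Im}z|\ge\kappa$, or $z$ is real and $|[\psi,\psi]|\ge\kappa$. In the second case $\|\psi^{-\sigma}\|\lesssim E^{-1}$, where $\sigma$ is the sign of $[\psi,\psi]$.
\end{prop}

\begin{proof}
For each dyadic $N\ge N_0$ choose barriers $p_N^+\in[N,2N)$ and $p_N^-\in(-2N,-N]$ for $(\omega,\operatorname{Re}z)$. Let the \emph{core} $\psi^{[N]}$ and the \emph{shells} $\psi^{[N,+]}$, $\psi^{[N,-]}$ be the restrictions of $\psi$ to
\[
(p_N^-,p_N^+],\qquad(p_N^+,p_{2N}^+],\qquad(p_{2N}^-,p_N^-],
\]
respectively. The core is supported in $|\ell|\le2N$, and $\psi^{[N,\sigma]}$ is supported in $N\le\sigma\ell\le4N$. By Lemma \ref{lem:cut}, the operator $\bK-z$ maps each of them to a vector of norm $O(N^{-\infty})$.

We first prove that
\begin{equation}\label{product}
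\|\psi_k\|\,\|\psi_\ell\|=O(|k|^{-\infty})\qquad\text{if }k\ne0,\quad|\ell|\le|k|,\quad\ell/k<1/400 .
\end{equation}
Fix $A>0$. We may assume that $|k|$ is large in terms of $A$. The site $k$ belongs to a shell $\psi^{[N,\sigma]}$, and $N\le\sigma k\le4N$. Let $n$ be dyadic with $N^{1/7}\le n<2N^{1/7}$. The site $\ell$ belongs to a piece $\varphi$, which is either the core $\psi^{[n]}$ or a shell $\psi^{[L,\sigma']}$ with $n\le L\le4N$.

Suppose that $\psi^{[N,\sigma]}$ and $\varphi$ both have norm at least $N^{-A}$. After normalization, their images under $\bK-z$ are still $O(N^{-\infty})$. For any vector $g$,
\begin{equation}\label{imz}
|\operatorname{Im}z|\,|[g,g]|\le\|(\bK-z)g\|\,\|g\|.
\end{equation}
Taking $g=\psi^{[N,\sigma]}$ and using \eqref{slope}, we find $\operatorname{Im}z=O(N^{-\infty})$. So both normalized pieces are $16N$-quasimodes at $(\omega,\operatorname{Re}z)$. Lemma \ref{lem:nonres} and \eqref{slope} give
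\[
0<\sigma\fs(\varphi)\le4/N .
\]
If $\varphi$ is the core, its normalization is also a $2n$-quasimode. Then $|\fs(\varphi)|\ge(2n)^{-5}>4/N$, a contradiction. If $\varphi=\psi^{[L,\sigma']}$, then \eqref{slope} gives $\sigma'=\sigma$ and $L\ge N/96$. Then $\ell/k\ge1/384$, again a contradiction. So one of the two pieces has norm less than $N^{-A}$, and \eqref{product} follows.

Since $\sum_\ell\langle\ell\rangle^{-2}<9$, there is a site $\ell_*$ with $\|\psi_{\ell_*}\|\ge(3\langle\ell_*\rangle)^{-1}$. Assertion (A) follows from \eqref{product}, applied to the sites $\ell$ and $\ell_*$ ordered by absolute value.

Let $\sigma$ be the sign of $\ell_*$. By (A) and \eqref{wrong}, we have $\|\psi^{-\sigma}\|\lesssim E^{-1}$. So there is a constant $E_0$ such that $\sigma[\psi,\psi]\ge\frac12$ when $E\ge E_0$. Then $z$ is real by \eqref{imz}, and (B) holds.

Finally, let $E<E_0$, so that the last bound in (B) is trivial. Let $g$ be the normalized restriction of $\psi$ to $|\ell|\le n$. By (A), we have $\|\psi-g\|+\|(\bK-z)g\|=O(n^{-\infty})$. Fix a large dyadic $n$, depending only on $N_0$ and the data. If $|\operatorname{Im}z|\le\frac12n^{-30}$, then $g$ is an $n$-quasimode at $(\omega,\operatorname{Re}z)$. Lemma \ref{lem:nonres} and (A3) give $|[g,g]|\ge c_0n^{-5}$. Hence $|[\psi,\psi]|\ge\frac12c_0n^{-5}$, and $z$ is real by \eqref{imz}. This proves (B) with $\kappa=\frac12\min\{n^{-30},c_0n^{-5}\}$.
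\end{proof}

\subsection{Proof of the reducibility theorem}

\subsubsection{Uniform bounds in finite dimension}

Let $\omega\in\Omega$, $T=2\pi/\omega$ and $\bM=U(T)$. If $\bM f=e^{-\ii zT}f$ with $|\operatorname{Re}z|\le1$, then $\psi(\omega t)=e^{\ii zt}U(t)f$ defines an eigenvector of $\bK$. For real $z$ we have $[\psi,\psi]=[f,f]$. By Proposition \ref{prop:loc}, every eigenvalue $w$ of $\bM$ satisfies
\begin{equation}\label{gap}
|w|=1\qquad\text{or}\qquad\big|\log|w|\big|\ge\kappa T,
\end{equation}
and in the first case $[f,f]\ne0$ for every eigenvector $f$.

The eigenvalues on the unit circle are therefore semisimple. Indeed, if $\bM f=wf$ and $\bM g=wg+f$, then $[g,f]=[\bM g,\bM f]$ forces $[f,f]=0$. Since $\bM$ preserves $[\cdot,\cdot]$, their eigenspaces are orthogonal for this form to one another and to the root spaces of the other eigenvalues. Choose a basis $(f_j)$ of eigenvectors for the sum of these eigenspaces with
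\[
[f_i,f_j]=\sigma_j\delta_{ij},\qquad\sigma_j=\pm1 .
\]
Let $z_j\in[-1,1]$ and $\psi_j$ be the corresponding exponents and eigenvectors of $\bK$. Let $E_j$ be the number given by Proposition \ref{prop:loc} for $\psi_j/\|\psi_j\|$. We order the indices so that $E_j$ is non-decreasing. We have $[\psi_i,\psi_j]=\sigma_j\delta_{ij}$ and $\|\psi_j\|^2\le1/\kappa$. Define
\[
\Phi c=\sum_jc_jf_j,\qquad\Psi u=\big(\sigma_j[u,f_j]\big)_j,\qquad Z=\diag\{z_j\}.
\]
If $P$ is the Riesz projection of $\bM$ for the eigenvalues off the unit circle, then
\begin{equation}\label{ident}
\Psi\Phi=\mathrm{Id},\qquad\Phi\Psi=\mathrm{Id}-P,\qquad\bM\Phi=\Phi e^{-\ii TZ}.
\end{equation}

\begin{lem}\label{lem:basis}
Let $|c|_s^2=\sum_jE_j^{2s}|c_j|^2$. For $|s|<\rho+1$,
\[
\|\Phi c\|_{\cH^s}\le C_s|c|_s,\qquad|\Psi u|_s\le C_s\|u\|_{\cH^s},
\]
where $C_s$ depends only on $s$, $N_0$ and the data.
\end{lem}

\begin{proof}
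Fix a dyadic $L\ge1$ and a sign $\sigma$. Consider the block of indices $j$ with $L\le E_j<2L$ and $\sigma_j=\sigma$, and let $Q$ be its cardinality. Until the last paragraph, $c$ is supported in this block.

We first show that $Q\lesssim L^2$. By \eqref{prop}, the eigenvalue equation and (A),
\[
\|\Lambda f_j\|\lesssim\|\Lambda\psi_j\|\lesssim\|\langle\cN\rangle\psi_j\|\lesssim L.
\]
Let $\Pi$ be the spectral projection of $\Lambda$ on $[0,CL]$, with $C$ so large that $\|(1-\Pi)f_j\|^2\le\frac12$. We have $\|\Phi c\|^2\ge|[\Phi c,\Phi c]|=|c|_0^2$. The kernel of $c\mapsto\Pi\Phi c$ has dimension at least $Q-\rank\Pi$. Evaluating the Hilbert--Schmidt norm of $(1-\Pi)\Phi$ on this kernel gives $Q-\rank\Pi\le Q/2$. So $Q\le2\rank\Pi\lesssim L^2$.

Next put $Xc=\sum_jc_j\psi_j\in\ell^2(\Z,\cH)$. By (B),
\[
\|Xc\|^2=|c|_0^2+2\|(Xc)^{-\sigma}\|^2\lesssim(1+QL^{-2})|c|_0^2\lesssim|c|_0^2 .
\]
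Let $b(s,m)$ be the operator norm of $\Lambda^s\langle\cN\rangle^mX$. By (A) and $Q\lesssim L^2$, the sites outside $L/400\le|\ell|\le800L$ contribute $O(L^{-\infty})$ to $b(0,m)$. Hence $b(0,m)\le C_mL^m$ for all $m\in\Z$. The eigenvalue equations read
\[
J\Lambda X-\omega\cN X=XZ-JWX .
\]
By (A2), duality and interpolation, $W$ is bounded for the norms $\|\Lambda^s\langle\cN\rangle^m\cdot\|$ with $|s|\le\rho$. It follows that
\begin{align*}
b(s+1,m)&\le C_m\,b(s,m+1)&&\text{for }0\le s\le\rho,\\
b(s-1,m+1)&\le C_m\,b(s,m)&&\text{for }-\rho\le s\le0.
\end{align*}
Therefore $b(s,0)\lesssim L^s$ for $s=\pm(\rho+1)$. Moreover,
\[
U(t)\Phi c=\sum_{m\ge0}\frac{(-\ii t)^m}{m!}(XZ^mc)(\omega t),\qquad\|Z\|\le1 .
\]
Take the norm in $L^2([0,T],\cH^s)$ and use \eqref{prop}. We obtain $\|\Phi c\|_{\cH^s}\lesssim L^s|c|_0$ for $s=\pm(\rho+1)$. Thus, for every $L'\in2^{\Z}$,
\[
\|\mathbf 1_{[L',2L')}(\Lambda)\Phi c\|\lesssim\min\{L/L',L'/L\}^{\rho+1}|c|_0 .
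\]

The Schur test over the blocks now gives the bound for $\Phi$ when $|s|<\rho+1$. The bound for $\Psi=\diag\{\sigma_j\}\Phi^*J$ follows by duality.
\end{proof}

\subsubsection{Passage to the limit}\label{sec:limit}

\begin{proof}[Proof of Theorem \ref{thm:red}]
Now $\dim\cH=\infty$. Let $\Pi_n$ be the projection on the span of $e_1,\dots,e_n$, and let $W_n=\Pi_nW\Pi_n$. The truncated systems satisfy (A1)--(A3) with the same data. Let $\Omega^{(n)}$ be the corresponding sets $\Omega$, and let $\Omega_\alpha$ be the set of frequencies which belong to infinitely many of them. Then $\meas\Omega_\alpha\ge1-\alpha$. Fix $\omega\in\Omega_\alpha$, and consider only those $n$ for which $\omega\in\Omega^{(n)}$.

Extend the truncated propagators by $e^{-\ii tJ\Lambda}$ on $\ker\Pi_n$. By (A2), $W(\theta)$ is compact and $W_n\to W$ in norm, uniformly in $\theta$. By the Duhamel formula the propagators converge in norm. In particular, \eqref{prop} holds for the full equation, $\bM_n\to\bM$ in norm, and $\bM-e^{-\ii TJ\Lambda}$ is compact.

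As $\bM$ is invertible, the analytic Fredholm theorem shows that its spectrum off the unit circle consists of isolated eigenvalues of finite multiplicity. They are limits of eigenvalues of $\bM_n$, so they satisfy \eqref{gap}. Hence there are finitely many. The Riesz projections $P_n$ converge in norm to the Riesz projection $P$ for these eigenvalues, and $\rank P_n=\rank P=:d$ for large $n$.

By Lemma \ref{lem:basis} and \eqref{ident}, we have $\|\Phi_nc\|_{\cH^s}\asymp|c|_s$ for $s=0$ and $s=\frac12$. The range of $\Phi_n$ has codimension $d$ in $\Pi_n\cH$. The min-max principle gives $\lambda_j\lesssim E_j^{(n)}\lesssim\lambda_{j+d}$. So $E_j^{(n)}$ is comparable to $j^{1/2}$, uniformly in $n$. After extension by zero, the operators
\[
\Phi_n:\mathrm h^s\to\cH^s,\qquad\Psi_n:\cH^s\to\mathrm h^s
\]
are therefore uniformly bounded for each $|s|<\rho+1$.

The embeddings $\cH^{1/2}\subset\cH$ and $\mathrm h^{1/2}\subset\mathrm h^0$ are compact. By a diagonal extraction, we may assume that $\Phi_n\to\Phi$ and $\Psi_n\to\Psi$ strongly for $s=0$, and that $z_j^{(n)}\to z_j$ for every $j$. The limits satisfy the same bounds and the identities \eqref{ident}. In particular, $P=\mathrm{Id}-\Phi\Psi$ is bounded on $\cH^s$ for $|s|<\rho+1$. Its range $\mathcal F$ is finite dimensional, and so lies in all these spaces.

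Identify $\mathcal F$ with $\C^d$, and choose a matrix $\mathbf B$ with $e^{-\ii T\mathbf B}=\bM|_{\mathcal F}$. It has no real eigenvalue. Put $\mathbf H^\infty=\mathbf B\oplus\diag\{z_j\}$ and $\mathcal U_0(f,c)=f+\Phi c$. Then $\mathcal U_0:\C^d\oplus\mathrm h^s\to\cH^s$ is an isomorphism, and $\bM\mathcal U_0=\mathcal U_0e^{-\ii T\mathbf H^\infty}$. Hence
\[
\mathcal U(\omega t):=U(t)\,\mathcal U_0\,e^{\ii t\mathbf H^\infty}
\]
is $T$-periodic in $t$. By \eqref{prop}, it is uniformly bounded together with its inverse. It is strongly continuous for $s=0$, and then for $|s|<\rho+1$ by interpolation and density. The integer $\rho$ was not used in the choice of $\Omega_\alpha$ or of $\mathcal U$.

If $\sup_\theta\|W(\theta)\|<\kappa$, the first alternative in Proposition \ref{prop:loc}(B) cannot occur, so $d=0$. If $J=\mathrm{Id}$, then $\bM_n$ is unitary and the $f_j$ are orthonormal. Then $d=0$ and $\Phi$ is a surjective isometry.
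\end{proof}

\section{Proof of the main results}

Since $\alpha$ is arbitrary, Theorem \ref{thm:red} gives reducibility for almost every $\omega\in[1,2]$. By rescaling time, it gives reducibility for almost every $\omega>0$.

\begin{proof}[Proof of Theorem \ref{THM1}]
We may assume that $\mu\le1$. Let $\overline{\mathcal W}$ be the mean of $\mathcal W$ over $\T$. Take $\cH=L^2(M)$ and
\[
J=\mathrm{Id},\qquad\Lambda=(-\Delta+\fm^2)^{\frac12}+\overline{\mathcal W}+C,\qquad W=\mathcal W-\overline{\mathcal W},
\]
where $C$ is a large constant. This constant only shifts the numbers $z_j$. Assumption (A3) is clear, and (A1) follows from the min-max principle. We have $\cH^s=\mathrm H^s$, with equivalent norms, for $0\le s\le1$ by interpolation. Since $\overline{\mathcal W}$ is bounded on every $\mathrm H^s$, this extends to all $s$ by induction and duality. So (A2) holds for every $\rho$, and Theorem \ref{thm:red} applies.
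\end{proof}

\begin{proof}[Proof of Theorem \ref{THM2}]
Let $\overline V$ be the mean of $V$ over $\T$. By (C2), the operator $\Lambda_0=(-\Delta+\fm^2+\overline V)^{1/2}$ is positive and invertible. Put $w^\pm=\Lambda_0^{1/2}u\pm\ii\Lambda_0^{-1/2}\partial_tu$. Then \eqref{KG} becomes \eqref{abs} for $w=(w^+,w^-)\in\cH=L^2(M)\oplus L^2(M)$, with
\[
J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\Lambda=\begin{pmatrix}\Lambda_0&0\\0&\Lambda_0\end{pmatrix},\qquad
W=\frac12\Lambda_0^{-\frac12}(V-\overline V)\Lambda_0^{-\frac12}\begin{pmatrix}1&1\\1&1\end{pmatrix}.
\]
Assumption (A1) holds, and (A2) holds with $\mu=1$ and $\rho=0$. By (C2) and the boundedness of $V$,
\[
\langle(\Lambda+W)w,w\rangle=2\|\partial_tu\|^2+2\langle(-\Delta+\fm^2+V)u,u\rangle\gtrsim\|\partial_tu\|^2+\|\Lambda_0u\|^2\gtrsim\|w\|^2 .
\]
This gives (A3). The operator $\Lambda_0$ generates the scale $\mathrm H^s$ for $|s|\le2$. So $(u,\partial_tu)\mapsto w$ is an isomorphism from $\mathrm E^s$ to $\cH^s$ for $|s|<1$, and Theorem \ref{thm:red} gives the first assertion. If $M$ is closed and $V$ is smooth, this map is an isomorphism for all $s$, and (A2) holds for every $\rho$.

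For the potentials $\varepsilon V$ with $\varepsilon$ small, the data can be chosen independently of $\varepsilon$, and $\|W\|\lesssim\varepsilon$. So for each $\alpha$ and all small $\varepsilon$, there are no hyperbolic modes outside a set of measure $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The group $e^{-\ii tZ}$ is isometric on $\mathrm h^s$, which gives the two-sided bounds for data in $\mathcal U(0)(\{0\}\oplus\mathrm h^s)$. Such a solution is a uniform limit of finite sums of continuous periodic functions multiplied by exponentials $e^{-\ii z_jt}$. Hence it is almost periodic. Since $\mathbf B$ has no real eigenvalue, $e^{-\ii t\mathbf B}f$ grows exponentially in at least one time direction for every $f\neq0$.
\end{proof}

\section{Appendix A}

Here we prove Theorem \ref{THM3}. The mechanism is an adiabatic pump in the sense of Thouless \cite{Th}, in the form of the frequency conversion of Martin--Refael--Halperin \cite{MRH}. A pump of strength $v$ needs slightly more than $1/v$ eigenvalues per unit interval, and it works on a frequency interval of length slightly less than $v$. At energy $E$ there are about $E$ eigenvalues per unit interval. So all frequencies can be covered as soon as $v\gg E^{-1/2}$.

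We use the adiabatic theorem in the following form \cite{ASY,Ne}.

\begin{prop}\label{adiab}
Let $A(y)$, $y\in[y_1,y_2]$, be a smooth family of Hermitian $2\times2$ matrices with eigenvalues $\pm1$, constant near $y_1$ and near $y_2$. The propagator of $\ii\epsilon u'=A(y)u$ maps a unit vector of $\ker(A(y_1)-1)$ to a unit vector of $\ker(A(y_2)-1)$, up to an error $O(\epsilon^m)$ for every $m$. The constants are uniform for bounded sets of such families in $C^\infty$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{THM3}]
Let $\lambda_a$ be the eigenvalues of $(-\Delta+\fm^2)^{1/2}$. Fix $\mu<\nu<\nu'<\frac12$, with $\nu<\frac13$ in the case of the torus. For large $E$ put
\[
v=E^{-\nu},\qquad\beta=E^{-\nu'},\qquad\epsilon=\beta/v .
\]

\emph{Step 1: the spectrum.} Every interval $[x,x+v)$ with $x\ge E$ contains $\gtrsim Ev$ eigenvalues, counted with multiplicity. On $\T^2$ this follows from Sierpi\'nski's estimate $\#\{j\in\Z^2:|j|\le x\}=\pi x^2+O(x^{2/3})$. On the lune, the eigenvalues of $-\Delta$ are $l(l+1)$ with $l=k+\sqrt2j$, where $k\ge0$ and $j\ge1$ are integers \cite{Gr}. So $\lambda_a=k+\sqrt2j+\frac12+O(1/l)$. The number $\sqrt2$ is badly approximable, so any $C/v$ consecutive multiples of it meet every arc of length $v/2$ in $\R/\Z$. Letting $j$ run up to $E/2$ proves the claim.

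\emph{Step 2: the pump.} Let $\chi:[0,2\pi]\to\R$ be smooth and equal to $0$, $\pi$, $2\pi$ near $y=0$, $\pi$, $2\pi$, respectively. Put
\[
S(y)=\begin{pmatrix}\cos\chi(y)&\sin\chi(y)\\ \sin\chi(y)&-\cos\chi(y)\end{pmatrix},\qquad
R(\phi)=\begin{pmatrix}1&0\\0&e^{\ii\phi}\end{pmatrix}.
\]
Let $A(\phi,y)=R(\phi)S(y)R(\phi)^*$ for $0\le y\le\pi$, and $A(\phi,y)=S(y)$ for $\pi\le y\le2\pi$. This is a smooth function on $\T^2$. For an integer $1\le q\le3/\beta$, consider the equation
\begin{equation}\label{pump}
\ii\partial_tu=-\ii\beta\partial_yu+vA(qy-\omega t,y)u\qquad\text{on }L^2(\T,\C^2).
\end{equation}
Given $\omega\in[1,2]$, choose $q$ so that $\zeta=q-\omega/\beta\in[-1,1]$. Along the characteristic $y=y_0+\beta(t-t_0)$, equation \eqref{pump} reads
\begin{equation}\label{ode}
\ii\epsilon\frac{du}{dy}=A(\phi_0+\zeta y,y)u,\qquad\phi_0=\frac{\omega y_0}\beta-\omega t_0 .
\end{equation}
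Its propagator over $[0,\pi]$ is $R(\phi_0)YR(\phi_0)^*$, where $Y$ is the propagator for $\phi_0=0$. Its propagator over $[\pi,2\pi]$ does not depend on $\phi_0$. Let $\mathbf e_1,\mathbf e_2$ be the standard basis of $\C^2$. By Proposition \ref{adiab}, $Y$ sends $\mathbf e_1$ to a multiple of $\mathbf e_2$, and the second propagator sends $\mathbf e_2$ to a multiple of $\mathbf e_1$, up to $O(E^{-\infty})$. So the propagator over $[0,2\pi]$ sends $\mathbf e_1$ to $ce^{\ii\phi_0}\mathbf e_1+O(E^{-\infty})$, where $|c|=1$ and $c$ does not depend on $\phi_0$. The same holds over $[y_0,y_0+2\pi]$ for $y_0$ near $0$, because $A$ is constant and diagonal there.

Fix a smooth function $g$ of unit $L^2$ norm, supported close to $y=0$. For $k\in\R$ let $g_k=g(y)e^{\ii ky}\mathbf e_1$, $|y|<\pi$. We have shown that, over any time interval of length $2\pi/\beta$, equation \eqref{pump} maps
\begin{equation}\label{cycle}
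g_k\longmapsto c'g_{k+\omega/\beta}+O(E^{-\infty}),\qquad|c'|=1 .
\end{equation}
Each cycle thus increases the energy $\beta k$ by $\omega$.

\emph{Step 3: truncation.} Let $\Pi$ be the projection on the Fourier modes $e^{\ii jy}$ with $E\le\beta j\le E\log E$. By unitarity and the Duhamel formula, the derivatives of order $m$ of the propagator of \eqref{ode} with respect to $(y,y_0,\phi_0)$ are $O(\epsilon^{-m})$. During one cycle, the solution starting from $g_k$ is therefore the periodization of $e^{\ii ky}G(t,y)$, where $G(t,\cdot)$ is supported in a short interval and $|\partial_y^mG|\le C_m(\beta\epsilon)^{-m}$. Since $\epsilon E\ge E^{1/2}$, integration by parts shows that this solution satisfies $\|(1-\Pi)u\|=O(E^{-\infty})$, provided that $2E\le\beta k\le E\log E-E$.

For such $k$, the Duhamel formula shows that \eqref{cycle} remains true when $A$ is replaced by $\Pi A\Pi$ in \eqref{pump}. The evolution is unitary, so the errors of successive cycles add up. After at most $E\log E$ cycles, the truncated equation carries $\Pi g_{2E/\beta}$ to a unimodular multiple of some $g_k$ with $\frac12E\log E\le\beta k\le\frac12E\log E+2$, up to $O(E^{-\infty})$.

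\emph{Step 4: embedding.} Take the direct sum of the truncated systems over all $1\le q\le3/\beta$. Its Hamiltonian, as a function of $\theta=\omega t$, does not depend on $\omega$. An interval of length $v$ contains the energies $\beta j$ of $\lesssim v\beta^{-2}=o(Ev)$ of its Fourier basis vectors. By Step 1, we can identify these basis vectors with distinct elements of an orthonormal eigenbasis of $(-\Delta+\fm^2)^{1/2}$ in such a way that $|\lambda_a-\beta j|\le v$. On their span define
\[
\mathcal W_E(\theta)=\diag\{\beta j-\lambda_a\}+\bigoplus_qv\,\Pi A(qy-\theta,y)\Pi,
\]
and put $\mathcal W_E=0$ on the orthogonal complement. On this span, \eqref{RS} with $\mathcal W=\mathcal W_E$ is exactly the direct sum of the truncated systems. Moreover,
\[
\|\partial_\theta^m\mathcal W_E\|_{\cL(\mathrm H^s,\mathrm H^{s+\mu})}\le C_{m,s}E^{\mu-\nu}(\log E)^{|s|+1}.
\]
Let $\mathcal W=\sum_n\mathcal W_{E_n}$, with $E_1$ large and $E_{n+1}=E_n^2$. The summands act on mutually orthogonal subspaces. The operator $\mathcal W$ satisfies (C1), and each of its seminorms tends to $0$ as $E_1\to\infty$. By Step 3, for every $\omega\in[1,2]$ and $s>0$ there is $c_s>0$ such that
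\[
\sup_t\|U(t)\|_{\cL(\mathrm H^s)}\ge c_s(\log E_n)^s\qquad\text{for all large }n.
\]
The uniform boundedness principle gives an unbounded solution.
\end{proof}

\end{document}
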